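\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks
\advance\textwidth by 2.9cm
\advance\oddsidemargin by -1.6cm
\advance\evensidemargin by -1.6cm
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sy}{\mathsf{y}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}

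\begin{document}

\title[Explosion for 2-D wave systems]{Explosion for 2-D wave systems with positive energy at and just above the critical exponential growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, for wave systems $u_{tt}-\Delta u+\nabla V(u)=0$ in two space dimensions, the thresholds suggested by the Moser-Trudinger inequality are thresholds for explosion. First, for every $q>1$ we construct a defocusing potential whose derivatives grow at most like $\exp(|u|^2\log^q|u|)$ and for which smooth solutions of arbitrarily small energy explode in finite time. Second, among the potentials $V\ge0$ with $|\nabla V|\lesssim e^{4\pi|u|^2}$, energy below $1$ implies global regularity, while explosion occurs at energies arbitrarily close to $1$. The examples apply to every domain, and to the stochastic equation when the noise vanishes on a disc.
\end{abstract}

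\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the explosion in finite time of solutions to nonlinear wave equations with a positive energy in two space dimensions. We study the system
\begin{equation}\label{eq-NLW}
u_{tt}-\Delta u+\nabla V(u)=0,\qquad u(0)=u_0,\quad u_t(0)=u_1,
\end{equation}
and its random perturbations, on $\R^2$ or on a bounded domain. The unknown takes values in $\R^m$ and $V:\R^m\to[0,\infty)$ is smooth. The conserved energy is
\[
\cH(u_0,u_1)=\int\bigl(|u_1|^2+|\nabla u_0|^2+2V(u_0)\bigr)\,dx .
\]

In dimension $d\ge3$ the critical nonlinearity is a power, and it is now known that supercritical powers can cause explosion in spite of the defocusing sign. Tao \cite{Tao} proved this for systems in dimension three. For the pure power equation we refer to Shao, Wei and Zhang \cite{SWZ1,SWZ2} and to Cadiot, Ionescu and Palasek \cite{CIP}. When $d=2$ no power is supercritical, and the Moser-Trudinger inequality points to the potential
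\begin{equation}\label{eq-V0}
V_0(w)=\frac1{8\pi}\bigl(e^{4\pi|w|^2}-1-4\pi|w|^2\bigr),\qquad \nabla V_0(w)=w\bigl(e^{4\pi|w|^2}-1\bigr).
\end{equation}
For scalar equations of this type, global existence was proved by Nakamura and Ozawa \cite{NO} for small data, by Ibrahim, Majdoub and Masmoudi \cite{IMM1} for energy at most $1$, and by Ibrahim and Jrad \cite{IJ} in bounded domains. Struwe \cite{Struwe} treated all smooth data for the nonlinearity $ue^{u^2}$ in the plane. Brze\'zniak and Rana \cite{BR} constructed local maximal solutions of the stochastic equation in the unit ball of $H^1$, and described what must happen if their life span is finite.

This theory involves two thresholds: the growth rate $e^{C|u|^2}$ and the energy level $1$. Beyond them the flow is known to be unstable or discontinuous \cite{IMM2,IJ}. Whether smooth solutions can actually break down is a different question, raised for supercritical growth in \cite[Remark 2.4]{MM}. To our knowledge no example of explosion for \eqref{eq-NLW} with $V\geq 0$ was known in dimension two.

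Our aim is to prove that, for systems, both thresholds are real. The results are stated precisely in Section \ref{sec-main}.
\begin{itemize}
\item[(I)] \emph{The growth rate.} If $|\nabla V|\lesssim e^{C|w|^2}$, then small energy implies global regularity. This fails as soon as the exponent is multiplied by $\log^q|w|$ with $q>1$, and so it fails for the growth $e^{|w|^p}$ with any $p>2$. The potential in our example satisfies $V_0\le V\le2V_0$ and the strong defocusing condition $w\cdot\nabla V\ge4V$. See Theorem \ref{thm-super}.
\item[(II)] \emph{The energy level.} In the class of potentials $V\ge0$ with $|\nabla V|\lesssim e^{4\pi|w|^2}$, the infimum of the energies at which explosion occurs in the plane is exactly $1$. See Theorems \ref{thm-global} and \ref{thm-crit}.
\end{itemize}
In particular, the global theory cannot be extended past these thresholds by an argument which applies to systems and uses only the properties of $V$ just listed.

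The general plan is due to Tao \cite{Tao}: one prescribes a stress-energy tensor, recovers $u$ from the Nash embedding theorem, and reads off the potential from $u$. His solution is discretely self-similar, and it is a supercritical scaling that makes this compatible with finite energy. In the plane the energy is scale invariant, and a self-similar solution would lose a fixed amount of it through the light cone at every scale. New mechanisms are therefore needed. Let $t$ be the time left until the explosion and $s=\log(1/t)$. In (I) the energy is stored in a ring at distance $t^2$ from the light cone. As the ring contracts, it leaves behind an incoming wave spread over about $s$ dyadic scales. Per unit of $s$ the solution loses an amount $c(s)$ of energy, while $|u|^2$ gains an amount of order $s\,c(s)$. Explosion occurs because $c$ can be integrable when $sc$ is not. In (II) a Moser function concentrates around a core of radius $e^{-\mu/t^2}$. Neither solution has a compact fundamental domain, so we also need quantitative embeddings. We obtain them from the spirals of Nash \cite{Nash1} and an iteration in the manner of K\"all\'en \cite{Kallen}.

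As in \cite{Tao}, the number of components is large and the potentials are built for the purpose; they oscillate rapidly in some directions. We claim nothing about scalar equations or about the stability of the explosions.

Section \ref{sec-notation} fixes the notation and collects the results we quote. The examples for (I) and (II) are constructed in Sections \ref{sec-super} and \ref{sec-crit}, which are independent of each other. Section \ref{sec-main} contains the main theorems and their consequence for the stochastic equation.

\section{Notation and conventions}\label{sec-notation}

We write $z=(t,x)\in\R^3$ and $\Box=\partial_t^2-\Delta$. Polar coordinates in the plane are $(r,\vartheta)$, and $B_T=\{r<T\}$. Points of the target $\R^m$ are denoted by $w$. We fix a smooth non-increasing function $\eta$ with $\eta=1$ on $(-\infty,1]$ and $\eta=0$ on $[2,\infty)$.

Equation \eqref{eq-NLW} is reversible. In Sections \ref{sec-super} and \ref{sec-crit} we place the singularity at $z=0$ and work in the cone
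\[
\cC_T=\{0<t\le T,\ r\le t\}.
\]
All statements in those sections concern $0<t<t_*$, where $t_*$ is small and may be decreased finitely many times.

\subsection{Stress-energy tensors}
A tensor means a symmetric $2$-tensor field, and inequalities between tensors are inequalities between quadratic forms. Put $g=-dt^2+|dx|^2$, $g_0=dt^2+|dx|^2$ and $Q(h)=-\tr_gh$. For a map $u$, the tensor $du^2$ has components $\partial_\mu u\cdot\partial_\nu u$. Given a tensor $h$ and a function $v$, let
\[
\sT[h,v]=h+\bigl(\tfrac12Q(h)-v\bigr)g,\qquad (\dv\sT)_\nu=-\partial_t\sT_{t\nu}+\partial_1\sT_{1\nu}+\partial_2\sT_{2\nu}.
\]
Direct differentiation gives
\begin{equation}\label{eq-div}
\dv\sT[du^2,v]=-(\Box u\cdot du+dv),\qquad -u\cdot\Box u=Q(du^2)-\tfrac12\Box|u|^2 .
\end{equation}
We shall use rotation invariant tensors
\begin{equation}\label{eq-radial}
\sT=e\,dt^2+2j\,dt\,dr+p\,dr^2+\sigma\,r^2d\vartheta^2 .
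\end{equation}
Such a tensor is smooth across $r=0$ if $e$, $p$, $j/r$ and $(\sigma-p)/r^2$ are smooth. Its divergence has components
\begin{equation}\label{eq-divrad}
r(\dv\sT)_t=\partial_r(rj)-\partial_t(re),\qquad r(\dv\sT)_r=\partial_r(rp)-\sigma-\partial_t(rj).
\end{equation}
For any $v$ we have $\sT=\sT[h,v]$, where
\begin{equation}\label{eq-h}
h=(p+\sigma+2v)\,dt^2+2j\,dt\,dr+(e-\sigma-2v)\,dr^2+(e-p-2v)\,r^2d\vartheta^2 .
\end{equation}
Moreover $Q(h)=2(p+\sigma-e)+6v$ and $\tr_{g_0}h+2v=2e$.

\subsection{Isometric embeddings}
We use the theorem of Nash \cite[Theorem 2]{Nash2}, applied on a three-dimensional torus, in the following form.

\begin{theorem}\label{thm-Nash}
Let $\mathsf b$ be a smooth compactly supported tensor on $\R^3$ such that $g_0+\mathsf b$ is positive definite. Then there is a smooth map $Z:\R^3\to\R^{30}$ with $Z(0)=0$ and $dZ^2=g_0+\mathsf b$ on the unit ball.
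\end{theorem}

We identify $\mathbb C$ with $\R^2$. For real functions $A$ and $\phi$,
\begin{equation}\label{eq-spiral}
d(Ae^{i\phi})^2=A^2d\phi^2+dA^2 .
\end{equation}
Let $\xi_1,\dots,\xi_6$ be the vectors $\frac12(\mathbf e_i\pm\mathbf e_k)$, $i<k$, where $(\mathbf e_i)$ is the standard basis of $\R^3$. The matrices $\xi_l\otimes\xi_l$ form a basis of the symmetric matrices, and their sum is the identity.

\subsection{The Moser-Trudinger inequality}
If $B\subset\R^2$ is a disc and $f\in H^1_0(B)$ satisfies $\|\nabla f\|_{L^2}\le1$, then by \cite{Moser}
\begin{equation}\label{eq-Moser}
\int_Be^{4\pi|f|^2}dx\le C|B| .
\end{equation}
This also holds for vector valued $f$, because $|\nabla|f||\le|\nabla f|$.

\subsection{Definition of an explosion}
\begin{definition}\label{def-expl}
Let $D$ be an open disc centred at $0$. Data $(u_0,u_1)\in C_c^\infty(D;\R^m)^2$ \emph{explode by time $T$} if $\overline{B}_T\subset D$ and the equation in \eqref{eq-NLW} has a smooth solution on $\{0\le t<T,\ r\le T-t\}$ which takes these data on $\overline B_T$ and satisfies $|u(t,0)|\to\infty$ as $t\nearrow T$.
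\end{definition}

By the local energy inequality, bounded solutions of class $C_tH^1\cap C^1_tL^2$ are unique in backward light cones, see e.g.\ \cite{SS}. Hence data which explode by time $T$ admit no bounded solution of this class on $[0,T)\times D$, whatever happens outside $D$.

\section{The supercritical example}\label{sec-super}

Fix $1<q_0<q$. We use the coordinates $s=\log(1/t)$, $\varrho=r/t$ and the functions
\[
c=\frac1{s(\log s)^{q_0}},\qquad E=\int_s^\infty c,\qquad \zeta=1-(1-t)\varrho^2,\qquad y=\sqrt\zeta,\qquad \nu=\frac{t\varrho^2}{\zeta}.
\]
A prime denotes $d/ds$. Thus $E'=-c$, $c'<0$ and $|c'|+|c''|\lesssim c/s$. In the cone we have $\sqrt t\le y\le1$ and $0\le\nu\le1$, and the metric
\[
\fg=ds^2+y^{-2}d\varrho^2+\varrho^2d\vartheta^2
\]
satisfies $t^{-2}g_0\lesssim\fg\lesssim(ty)^{-2}g_0$.

For $M\ge3$ put $\Omega_M=\{0<t<t_*,\ r<t+t^M\}$. On $\Omega_3$ we have $\zeta\ge t/2$. A smooth function or tensor is called \emph{tame} if each of its Cartesian derivatives, of order zero or more, is bounded by a power of $1/t$.

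\subsection{The tensor}

\begin{lemma}\label{lem-tensor}
There is $\delta>0$ with the following property. For every tame $v$ on $\Omega_3$ with $0\le v\le1/t$ there is a tame tensor $h$ on $\Omega_3$ such that $\dv\sT[h,v]=0$ and, in the cone,
\begin{equation}\label{eq-tensor}
h\ge\frac c{20}\,\fg,\qquad t^2Q(h)\ge\frac{\delta c}y-3c,\qquad \int_{B_t}(\tr_{g_0}h+2v)\,dx=2\pi cs+4\pi E .
\end{equation}
\end{lemma}

\begin{proof}[\textbf{Proof of Lemma \ref{lem-tensor}}]
Put
\[
\cE=-\tfrac12c\log\zeta+E\nu,\qquad \Pi=c\bigl(\tfrac18-\delta y\bigr).
\]
The term $E\nu$ is the ring mentioned in the Introduction. Define $\sT$ by \eqref{eq-radial} with
\[
re=\partial_r\cE,\qquad rj=\partial_t\cE,\qquad t^2p=2\cE_s+\varrho\cE_\varrho+\Pi,\qquad \sigma=\partial_r(rp)-\partial_t^2\cE .
\]
Subscripts $s$ and $\varrho$ denote derivatives in the coordinates $(s,\varrho)$. By \eqref{eq-divrad}, $\dv\sT=0$. Since $\cE/r^2$ and $\Pi$ are tame functions of $t$ and $r^2$, the tensor $\sT$ is smooth and tame. Let $h$ be given by \eqref{eq-h}. The last identity in \eqref{eq-tensor} holds because the integral equals $4\pi\cE|_{\varrho=1}$, and $\zeta=t$, $\nu=1$ when $\varrho=1$.

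\textbf{Step 1: formulae for $h$ and $Q(h)$.} Write $X=1-\varrho^2$, $I=\cE_\varrho/\varrho$ and $J=\cE_s-\cE_{ss}$. From $t\partial_t=-\partial_s-\varrho\partial_\varrho$ and $t\partial_r=\partial_\varrho$ we get
\[
t^2e=I,\qquad t^2j=-\cE_s/\varrho-\varrho I,\qquad t^2\sigma=J+\Pi+\varrho\Pi_\varrho .
\]
We insert this into \eqref{eq-h} and use $dt/t=-ds$, $dr/t=d\varrho-\varrho\,ds$. With
\[
\fq=t^{-2}(dt^2-dr^2)=X\,ds^2+2\varrho\,ds\,d\varrho-d\varrho^2
\]
the result is
\begin{align}
h&=I\,d\varrho^2+\Pi\,ds^2+\frac{2\cE_s}\varrho\,ds\,d\varrho+\bigl(J+\Pi+\varrho\Pi_\varrho+2t^2v\bigr)\fq \label{eq-hform}\\
&\qquad+\bigl(XI-2\cE_s-\Pi-2t^2v\bigr)\varrho^2d\vartheta^2,\nonumber\\
t^2Q(h)&=-2XI+4\cE_s+2J+4\Pi+2\varrho\Pi_\varrho+6t^2v. \label{eq-Qform}
\end{align}

\textbf{Step 2: the coefficients.} We have $X/\zeta=1-\nu$, $(\log\zeta)_s=-\nu$, $\nu_s=-\nu(1-\nu)$ and $\nu_\varrho=2t\varrho/\zeta^2$. Hence
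\[
I=\frac{(1-t)c}\zeta+\frac{2Et}{\zeta^2},\qquad \cE_s=-\tfrac12c'\log\zeta-\tfrac12c\nu-E\nu(1-\nu),\qquad \varrho\Pi_\varrho=\delta c\Bigl(\frac1y-y\Bigr).
\]
In the cone all three terms of $\cE_s$ are non-positive. Therefore
\begin{equation}\label{eq-ang}
XI-2\cE_s\ge(1-t)c(1-\nu)+c\nu\ge(1-t)c .
\end{equation}
Next, $|\log\zeta|\le2\varrho^2/y$, $t/\zeta\le\sqrt t/y$ and $E\sqrt t\le c/s$. These bounds apply to the formula for $\cE_s$ and to its $s$-derivative, and give
\begin{equation}\label{eq-err}
|\cE_s|+|\cE_{ss}|\lesssim\frac{c\varrho^2}{sy},\qquad XI\le c+\frac{2c}{sy},\qquad t^2v\le\frac cs .
\end{equation}

\textbf{Step 3: conclusion.} Since $X\le y^2$, we have $-2y\,\fg\le\fq\le2y\,\fg$. Also $ds^2+\fq\ge\frac12ds^2-3\,d\varrho^2$. Thus \eqref{eq-hform}, \eqref{eq-ang} and \eqref{eq-err} yield
\[
h\ge c\Bigl[\tfrac1{16}ds^2+\bigl(\tfrac58-t\bigr)y^{-2}d\varrho^2+\bigl(\tfrac78-t\bigr)\varrho^2d\vartheta^2\Bigr]-C\bigl(\delta+s^{-1}\bigr)c\,\fg ,
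\]
with $C$ independent of $\delta$. This gives the first inequality in \eqref{eq-tensor} for a small fixed $\delta\le1/8$. Finally, by \eqref{eq-Qform} and \eqref{eq-err},
\[
t^2Q(h)\ge\frac{2\delta c}y-3c-\frac{Cc}{sy},
\]
which gives the second one.
\end{proof}

\subsection{The amplitude}
The following function will be, up to a constant factor, the leading part of $|u|^2$:
\[
b=\tfrac12cs^2-c\,L\log(1+y),\qquad L=\log(\zeta/t)=s+2\log y .
\]
It is tame, and $b=\frac12cs^2(1+O(1/s))$ on $\Omega_3$.

\begin{lemma}\label{lem-b}
In the cone, $db^2\lesssim c^2s^2\,\fg$ and
\begin{equation}\label{eq-boxb}
t^2\Box b=-\bigl(\tfrac12+o(1)\bigr)cs+O(c/y).
\end{equation}
\end{lemma}

\begin{proof}[\textbf{Proof of Lemma \ref{lem-b}}]
Here we regard $b$ as a function of $s$ and $y$. Both partial derivatives are $O(cs)$, and $dy^2\lesssim\fg$. This proves the first claim.

Write $\langle f,k\rangle=t^2(f_tk_t-\nabla f\cdot\nabla k)$. We have $\langle s,s\rangle=t^2\Box s=1$. From $\zeta=1-r^2(t^{-2}-t^{-1})$ we obtain
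\[
\langle\zeta,\zeta\rangle=-4\zeta(1-\zeta)+O(t),\qquad t^2\Box\zeta=6\zeta-2+O(t),\qquad \langle s,\zeta\rangle=O(1).
\]
Consequently
\[
\langle y,y\rangle=y^2-1+O(t/y^2),\qquad t^2\Box y=2y+O(t/y^3),\qquad \langle s,y\rangle=O(1/y).
\]
In particular $\langle y,y\rangle=O(1)$ and $t^2\Box y=O(1/y)$. For $\phi=\log(1+y)$ the chain rule gives
\[
t^2\Box\phi=\frac{2y}{1+y}+\frac{1-y^2}{(1+y)^2}+O(t/y^3)=1+O(t/y^3).
\]
The function $f=cL$ satisfies $f_s,f_{ss}=O(c)$, $f_y,f_{sy}=O(c/y)$ and $f_{yy}=O(c/y^2)$. So $t^2\Box f=O(c/y^2)$ and $\langle f,\phi\rangle=O(c/y)$. We also have $\phi\le y$, $Lt/y^2=Le^{-L}\le1$ and $L=s+O(1/y)$. Hence $t^2\Box(f\phi)=cs+O(c/y)$. Finally, $B=\frac12cs^2$ satisfies $t^2\Box B=B'+B''=(\frac12+o(1))cs$.
\end{proof}

For a small $\eps>0$ we put
\[
a=\sqrt{2\eps b},\qquad v=\tfrac32V_0(a),
\]
where $V_0(a)$ is the value of $V_0$ at a vector of length $a$. Then $a\to\infty$ and $a^2=o(s)$. Therefore $a$ and $v$ are tame, and $v=t^{-o(1)}$. Let $h$ be the tensor associated with $v$ by Lemma \ref{lem-tensor}, and let
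\[
H=h-da^2-d(az)^2 .
\]

\begin{lemma}\label{lem-collar}
If $\eps$ is small and $M$ is large, then on $\Omega_M$
\begin{equation}\label{eq-collar}
H\ge2g_0,\qquad Q(h)-\tfrac12\Box\bigl(a^2(1+|z|^2)\bigr)\ge1/t .
\end{equation}
\end{lemma}

\begin{proof}[\textbf{Proof of Lemma \ref{lem-collar}}]
We first work in the cone. By Lemma \ref{lem-b}, $da^2=\eps\,db^2/(2b)\lesssim\eps c\,\fg$. Hence $d(az)^2\le2a^2g_0+2|z|^2da^2=o(c)\,\fg$. For small $\eps$ we get $H\ge\frac c{40}\fg\ge3g_0$.

The same lemma shows that $t^2\Box(b|z|^2)=O(t^2cs^2/y)$. By \eqref{eq-tensor} and \eqref{eq-boxb},
\[
t^2\Bigl[Q(h)-\eps\Box\bigl(b(1+|z|^2)\bigr)\Bigr]\ge\frac{\delta c}y-3c+\eps\Bigl(\frac{cs}3-\frac{Cc}y\Bigr)\ge\frac{\eps cs}4\ge2t,
\]
provided $C\eps\le\delta$. Both quantities in \eqref{eq-collar} are tame. By the mean value theorem, the weaker inequalities \eqref{eq-collar} persist within distance $t^M$ of the cone if $M$ is large.
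\end{proof}

\subsection{The embedding}

\begin{lemma}\label{lem-embed}
Let $H\ge2g_0$ be a tame tensor on $\Omega_M$. Then there is a smooth map $U$ from $\Omega'=\{0<t<t_1,\ r<t+\frac12t^M\}$ to $\R^{222}$, for some $t_1>0$, such that $dU^2=H$ and
\begin{equation}\label{eq-Ubounds}
|U|\lesssim t,\qquad \bigl|\Box|U|^2\bigr|\lesssim1,\qquad |\partial^\alpha U|\le C_\alpha\exp(C_\alpha s\log\log s)\quad\text{for all }\alpha .
\end{equation}
\end{lemma}

\begin{proof}[\textbf{Proof of Lemma \ref{lem-embed}}]
Take $\varphi\in C_c^\infty((-1,1))$ with $\sum_{k\in\mathbb Z}\varphi(\cdot-k)^2=1$. For a large constant $P>M$, integers $k\ge k_0$ and $n\in\mathbb Z^3$, let
\[
\chi_{kn}(z)=\varphi(s-k)\prod_{i=0}^2\varphi(e^{Pk}z_i-n_i).
\]
We keep only those $\chi_{kn}$ whose support meets $\{r<t+\frac12t^M\}$. For $k_0$ large, each of them is supported in a cube of side $2e^{-Pk}$ contained in $\Omega_M$. Their squares sum to $1$ on $\Omega'$, with $t_1=e^{-k_0}$.

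Let $H'=H-g_0\ge g_0$, and let $R_{kn}$ be the square root of the matrix $H'$ at the centre of the cube. As $H'$ is tame, the matrix $R_{kn}^{-1}H'R_{kn}^{-1}$ differs from the identity by $O(e^{(C-P)k})$ on the cube, with $C$ independent of $P$. We fix $P>C$ and expand this matrix in the basis $\xi_l\otimes\xi_l$. The coefficients lie in $[\frac12,2]$, so on the cube
\[
H'=\sum_{l=1}^6A_{knl}^2\,d\ell_{knl}^2,\qquad \ell_{knl}(z)=(R_{kn}\xi_l)\cdot z .
\]
The $C^N$ norms of $\alpha_{knl}=\chi_{kn}A_{knl}$ are at most $C_Ne^{C_Nk}$. Put $N_k=\exp(k\log\log k)$ and
\[
U_{knl}=N_k^{-1}\alpha_{knl}\exp(iN_k\ell_{knl}).
\]
Distinct pairs $(k,n)$ which are congruent modulo $2$ give disjoint supports. Summing the $U_{knl}$ over each of the $16$ classes, for each $l$, we obtain a map $\widetilde U$ with values in $\mathbb C^{96}$. By \eqref{eq-spiral}, on $\Omega'$,
\[
d\widetilde U^2=H'+\mathsf b,\qquad \mathsf b=\sum N_k^{-2}d\alpha_{knl}^2,\qquad |\widetilde U|^2=\sum N_k^{-2}\alpha_{knl}^2 .
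\]
Since $N_k$ grows faster than any exponential, the last two series converge in $C^N(\R^3)$ for every $N$. Thus their sums are smooth \emph{across the origin}, and vanish there to infinite order. Moreover $\mathsf b\le\frac12g_0$ if $k_0$ is large. Theorem \ref{thm-Nash} provides a smooth $Z$ with $dZ^2=g_0-\mathsf b$. The map $U=(\widetilde U,Z)$ has all the required properties.
\end{proof}

\subsection{The potential}
On $\Omega'$ we now define
\[
u=(a,\,az,\,U)\in\R\times\R^3\times\R^{222}.
\]
Then $du^2=h$. From \eqref{eq-div}, \eqref{eq-collar} and \eqref{eq-Ubounds} we deduce that
\begin{equation}\label{eq-usuper}
\Box u\cdot du+dv=0,\qquad -u\cdot\Box u\ge t^{-1}-C,\qquad |u|^2=a^2+o(1).
\end{equation}

\begin{proposition}\label{prop-super}
There is a smooth function $\Theta:\R^{226}\to[0,1]$ with $w\cdot\nabla\Theta(w)\ge0$ such that $V=(1+\Theta)V_0$ satisfies
\begin{equation}\label{eq-growth}
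|\nabla^kV(w)|\le C_k\exp\bigl(|w|^2\log^q(e+|w|)\bigr),\qquad k\ge0,
\end{equation}
and such that $V(u)=v$ and $\Box u+\nabla V(u)=0$ in $\cC_T$ for small $T$. One can arrange that $\Theta=0$ on any given ball.
\end{proposition}

\begin{proof}[\textbf{Proof of Proposition \ref{prop-super}}]
The value and the gradient which $\Theta$ must have at $u(z)$ are
\[
\theta=\frac v{V_0(u)}-1,\qquad \Xi=-\frac{\Box u}{V_0(u)}-\frac{v\,\nabla V_0(u)}{V_0(u)^2}.
\]
The three assertions in \eqref{eq-usuper}, together with $u\cdot\nabla V_0(u)=t^{-o(1)}$, show that
\begin{equation}\label{eq-Xi}
d\theta=\Xi\cdot du,\qquad \Xi\cdot u\ge0,\qquad \tfrac14\le\theta\le\tfrac34 .
\end{equation}
Write $w=(w^0,w',w'')$ and $\Xi=(\Xi^0,\Xi',\Xi'')$ according to the splitting of $\R^{226}$. The map
\[
\Phi(\tau,z,\varsigma)=e^\tau\bigl(a(z),\,a(z)z,\,U(z)+\varsigma\bigr)
\]
is a diffeomorphism from $\R\times\Omega'\times\R^{222}$ onto an open subset of $\R^{226}$. Its inverse is
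\begin{equation}\label{eq-inv}
z=w'/w^0,\qquad e^\tau=w^0/a(z),\qquad \varsigma=e^{-\tau}w''-U(z).
\end{equation}
For a small $t_2>0$ let $\chi(z)=\eta(t/t_2)\,\eta(8(r-t)/t^M)$. We put $\Theta=0$ outside the range of $\Phi$, and
\[
\Theta\circ\Phi=\chi(z)\,\eta(-2\tau)\Bigl[\theta(z)+\tfrac14\tanh\bigl(4\tau\,(\Xi\cdot u)(z)+4\,\Xi''(z)\cdot\varsigma\bigr)\Bigr].
\]
By \eqref{eq-Xi} this function takes values in $[0,1]$ and is non-decreasing in $\tau$. The latter means that $w\cdot\nabla\Theta\ge0$.

Where $\Theta\ne0$ we have $\tau\ge-1$, so $a(z)\le e\,w^0$. Since $a\to\infty$ as $t\to0$, every bounded part of $\{\Theta\neq0\}$ lies in a compact subset of the range of $\Phi$. Hence $\Theta$ is smooth. It vanishes on a given ball if $t_2$ is small.

Let $z\in\cC_T$ with $T<t_2$. At $(0,z,0)$ the function $\Theta\circ\Phi$ equals $\theta$. Its derivatives in $\tau$, $z$ and $\varsigma$ are $\Xi\cdot u$, $\Xi\cdot du$ and $\Xi''$. So $\Theta(u)=\theta$ and $\nabla\Theta(u)=\Xi$, which is to say $V(u)=v$ and $\nabla V(u)=-\Box u$.

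It remains to prove \eqref{eq-growth}. By \eqref{eq-Ubounds} and \eqref{eq-inv},
\[
|\nabla^k\Theta(w)|\le C_k(1+|w|)^{C_k}\exp(C_ks\log\log s),
\]
where $s$ is evaluated at $z=w'/w^0$. On the support of $\Theta$ we have $s(\log s)^{-q_0}\lesssim a^2\lesssim|w|^2$, and thus $s\lesssim|w|^2\log^{q_0}(e+|w|)$. As $q_0<q$ and $|\nabla^kV_0|\le C_ke^{5\pi|w|^2}$, the estimate follows.
\end{proof}

\section{The critical example}\label{sec-crit}

The notation of Section \ref{sec-super} is not used here. Fix $\kappa\in(0,1)$ and put
\[
\mu=\frac{1+\kappa}{2\pi},\qquad \eps=\frac\kappa{20},\qquad \lambda=e^{-\mu/t^2},\qquad R=\frac r\lambda,\qquad \Gamma=e^{-R^2/2}.
\]
The \emph{core} is the set $\cK=\{0<t<t_*,\ R<3\lambda^{-\eps}\}$.

Let $\cS$ be the class of smooth functions, defined on $\cK$ for small $t$, which satisfy $|\partial^\alpha f|\le C_\alpha\lambda^{-(1+2\eps)|\alpha|}$ for all $\alpha$. It is an algebra and is stable under composition with smooth functions. It contains $t$, the functions $\lambda^\beta t^{-n}$ with $\beta>0$, and the components of $\lambda^{\eps-1}x$. It also contains $f(x/\lambda)$ whenever $f$ and all its derivatives are bounded. A function is \emph{negligible} if it belongs to $\lambda^n\cS$ for every $n$.

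\subsection{The tensor}
Let $\mathsf G(R)$ be a smooth radial function on $\R^2$ equal to $-\log R$ for $R\ge1$, and let $\sy=-R\mathsf G'(R)$. We set
\[
a=2+\frac\mu t+t\,\mathsf G(R).
\]
For $R\ge1$ this is the free wave $a=2+t\log(1/r)$. Since $\partial_t\log\lambda=2\mu/t^3$,
\begin{equation}\label{eq-a}
a_r=-\frac{t\sy}r,\qquad a_t=\frac\mu{t^2}(2\sy-1)+\mathsf G,\qquad \Box a=\frac{t\,\sy_r}r+a_{tt}.
\end{equation}

\begin{lemma}\label{lem-core}
There is a smooth tensor $H$, supported in $\{R\le2\lambda^{-\eps}\}$, such that
\begin{equation}\label{eq-core}
\dv\sT[da^2+H,0]=0,\qquad \int\tr_{g_0}H\,dx=4\pi\kappa+O(t^2).
\end{equation}
On $\cK$ it equals $\lambda^{-2}\Gamma\widehat H$ up to a negligible tensor. Here the matrix of $\widehat H$ in the coframe
\[
\omega=\bigl(t\,dt/\sqrt2,\ \sqrt\kappa\,dx_1,\ \sqrt\kappa\,dx_2\bigr)
\]
is the identity plus a matrix with entries in $t^2\cS$.
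\end{lemma}

\begin{proof}[\textbf{Proof of Lemma \ref{lem-core}}]
The functions $f_0=r\,a_t\Box a$ and $f_1=r\,a_r\Box a$ are supported in $\{R\le1\}$. Let $\mathsf w(t)=\int_0^\infty f_0\,dr$. By \eqref{eq-a},
\[
\mathsf w=\frac\mu t\int_0^1(2\sy-1)\,d\sy+t\int_0^1\mathsf G\,\sy'\,dR+\int_0^\lambda r\,a_ta_{tt}\,dr .
\]
The first integral vanishes, and the last is $\lambda^2$ times a polynomial in $1/t$. Therefore $E(t)=\kappa-\int_0^t\mathsf w$ belongs to $\kappa+t^2\cS$.

With $\gamma=\eta(\lambda^\eps R)\Gamma$ and $\cE=E(1-\gamma)$, define $\sT$ by \eqref{eq-radial} and
\[
re=\cE_r,\qquad rj=\cE_t+\int_0^rf_0,\qquad r^2p=\frac{t^2}2(1-\gamma-\sy^2),\qquad \sigma=\partial_r(rp)-\partial_t(rj)-f_1 .
\]
This tensor is smooth across $r=0$ and vanishes for $R\ge2\lambda^{-\eps}$. By \eqref{eq-divrad}, $\dv\sT=\Box a\,da$. Let $H$ be given by \eqref{eq-h} with $v=0$. Then \eqref{eq-core} follows from \eqref{eq-div} and from $2\int e\,dx=4\pi E$.

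Replacing $\gamma$ by $\Gamma$ changes $H$ on $\cK$ by a negligible tensor, so we make this replacement. Then $e=E\lambda^{-2}\Gamma$ and $p=t^2\lambda^{-2}\Gamma\,\mathsf p(R)$. Here $\mathsf p$ is a smooth radial function with $\mathsf p(0)=\frac14$ and $\mathsf p=-1/(2R^2)$ for $R\ge1$. As $f_1=-t^2\sy\sy_r/r-t\sy a_{tt}$,
\[
p+\sigma=\frac1r\partial_r(r^2p)-f_1-\partial_t(rj)=\frac{t^2\Gamma}{2\lambda^2}+\mathsf r,\qquad \mathsf r=t\sy a_{tt}-\partial_t(rj).
\]
We claim that $rj$ and $\mathsf r$ belong to $R^2\Gamma\lambda^{-3\eps}\cS$. For $R\ge1$ this follows from $a_{tt}=0$ and $rj=\Gamma(\mathsf w-2\mu ER^2/t^3)$. For $R\le2$, both are smooth radial functions of $x/\lambda$ vanishing at $0$, and all their derivatives in the variables $(t,x/\lambda)$ are bounded by powers of $1/t$. The claim follows. Now \eqref{eq-h} reads
\begin{align*}
H&=\lambda^{-2}\Gamma\Bigl[\tfrac12t^2dt^2+(E-t^2\mathsf p)|dx|^2+t^2\bigl(2\mathsf p-\tfrac12\bigr)dr^2\Bigr]+\mathsf r\,(dt^2-dr^2)+2j\,dt\,dr .
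\end{align*}
Since $r\,dr=x\cdot dx$ and $x\in\lambda^{1-\eps}\cS$, the last two terms have Cartesian components in $\lambda^{-2}\Gamma\lambda^{1/2}\cS$. This proves the lemma.
\end{proof}

\subsection{The embedding}
To reach the constant $4\pi$ we cannot afford the high frequencies used in Lemma \ref{lem-embed}. We use the frequency $N=\lambda^{-1-3\eps}$ and remove the error by iteration.

\begin{lemma}\label{lem-Kallen}
There is a smooth $\mathbb C^6$-valued map $U$, supported in $\{R\le2\lambda^{-\eps}\}$, such that $H-dU^2$ is negligible and $|\partial^\alpha U|\le C_\alpha\lambda^{3\eps}N^{|\alpha|}$ for all $\alpha$.
\end{lemma}

\begin{proof}[\textbf{Proof of Lemma \ref{lem-Kallen}}]
Write $\xi_l=(\xi_l^0,\xi_l')\in\R\times\R^2$ and define
\[
\phi_l=-\frac{\xi_l^0}{\sqrt2}\int_t^{t_*}N(t')\,t'\,dt'+\sqrt\kappa\,N\,\xi_l'\cdot x .
\]
Because $x\,\partial_t\log N\in\lambda^{1/2}\cS$, we have $d\phi_l=N\,\tilde\xi_l\cdot\omega$ with $\tilde\xi_l-\xi_l\in t^2\cS$. Hence every tensor has a unique expansion $\mathsf h=\sum_l\mathcal L_l(\mathsf h)(\tilde\xi_l\cdot\omega)^2$. In the coframe $\omega$, the linear forms $\mathcal L_l$ have coefficients in $\cS$, and $\mathcal L_l(\widehat H)\to1$ as $t\to0$.

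Let $A=\Gamma^{1/2}/(\lambda N)$ and $\mathsf P\alpha=N^{-1}(d\alpha+\alpha\,d\log A)$. If $\alpha\in\lambda^\beta\cS$, the coefficients of $\mathsf P\alpha$ in the coframe $\omega$ belong to $\lambda^{\beta+\eps/2}\cS$. By \eqref{eq-spiral},
\[
\sum_ld\bigl(A\alpha_le^{i\phi_l}\bigr)^2=\lambda^{-2}\Gamma\sum_l\Bigl[\alpha_l^2(\tilde\xi_l\cdot\omega)^2+(\mathsf P\alpha_l)^2\Bigr].
\]
So it suffices to find $\alpha\in\cS^6$ which solves, up to a negligible error,
\[
\alpha=\mathcal T(\alpha),\qquad \mathcal T_l(\alpha)=\Bigl[\mathcal L_l\Bigl(\widehat H-\sum_k(\mathsf P\alpha_k)^2\Bigr)\Bigr]^{1/2}.
\]
The map $\mathcal T$ sends $\cS^6$ to itself, since the expression under the root tends to $1$. Moreover, if $\alpha,\tilde\alpha\in\cS^6$ and $\alpha-\tilde\alpha\in\lambda^\beta\cS^6$, then $\mathcal T(\alpha)-\mathcal T(\tilde\alpha)\in\lambda^{\beta+\eps}\cS^6$. Thus the iterates $\alpha^n=\mathcal T^n(1,\dots,1)$ satisfy $\alpha^{n+1}-\alpha^n\in\lambda^{n\eps}\cS^6$.

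Choose $t_n\searrow0$ so fast that $\eta(t/t_n)(\alpha^{n+1}-\alpha^n)$ is defined on $\cK$ and obeys the bounds of the class $\lambda^{(n-1)\eps}\cS$, up to order $n$, with constant $2^{-n}$. Put
\[
\alpha=\alpha^1+\sum_{n\ge1}\eta(t/t_n)(\alpha^{n+1}-\alpha^n).
\]
Then $\alpha-\alpha^n\in\lambda^{(n-1)\eps}\cS^6$ for every $n\geq1$, so $\alpha-\mathcal T(\alpha)$ is negligible. We take $U_l=\eta(\lambda^\eps R)A\alpha_le^{i\phi_l}$. The cut-off produces a negligible error, because $\Gamma$ is super-exponentially small where it acts. The bounds on $U$ follow from $A=\lambda^{3\eps}\Gamma^{1/2}$ and $d\phi_l\in N\cS$.
\end{proof}

The tensor $\mathsf b=\eta(t/t_1)(H-dU^2)$, extended by zero, is smooth on $\R^3$. It is uniformly small if $t_1$ is small. Let $Z$ be given by Theorem \ref{thm-Nash}, and define, for $0<t<t_1$ and $|z|<1$,
\[
u=(a,\,U,\,z,\,Z)\in\R\times\R^{12}\times\R^3\times\R^{30}.
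\]
Then $du^2=da^2+H+2g_0$. Constant tensors are divergence free, so \eqref{eq-div} and \eqref{eq-core} give
\begin{equation}\label{eq-normal}
\Box u\cdot du=0 .
\end{equation}
In other words, $\Box u$ is normal to the range of $u$. On $\cK$ we have
\begin{equation}\label{eq-ucrit}
|\Box u|\lesssim\lambda^{-2-3\eps},\qquad a\ge1+(1-\eps)\mu/t,
\end{equation}
and $|\partial^\alpha u|\le C_\alpha\lambda^{-2|\alpha|}$ for $r<1/2$ and $|\alpha|\geq1$.

\subsection{The potential}

\begin{proposition}\label{prop-crit}
There is a smooth bounded function $V:\R^{46}\to[0,\infty)$, vanishing only at $0$, such that
\begin{equation}\label{eq-critgrowth}
|\nabla V(w)|\le Ce^{4\pi|w|^2},\qquad |\nabla^kV(w)|\le C_ke^{C_k|w|^2},\quad k\ge2,
\end{equation}
and $\Box u+\nabla V(u)=0$ in $\cC_T$ for small $T$.
\end{proposition}

\begin{proof}[\textbf{Proof of Proposition \ref{prop-crit}}]
\textbf{Step 1: the force outside the core.} Denote by $w_z\in\R^3$ and $w_Z\in\R^{30}$ the last two blocks of $w$, and put $\varsigma=w_Z-Z(w_z)$. Let
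\[
\Theta_1(w)=-\eta(|w_z|/\delta)\,\eta(|\varsigma|/\delta)\,(\Box Z)(w_z)\cdot\varsigma ,
\]
with $\delta$ so small that $|\Theta_1|\le\frac14$. All derivatives of $\Theta_1$ are bounded. It vanishes on the range of $u$, so its gradient there is normal. By \eqref{eq-normal} the field
\[
\mathsf N=-\Box u-\nabla\Theta_1(u)
\]
is normal too. Suppose that $|z|<\delta$ and $R>2\lambda^{-\eps}$. Then $\Box u=(0,0,0,\Box Z)$, and \eqref{eq-normal} gives $\Box Z\cdot dZ=0$. Hence $\mathsf N=0$ at such points.

\textbf{Step 2: a tubular neighbourhood.} Let $z_0\in\cK$, $\lambda_0=\lambda(z_0)$ and $|w-u(z_0)|<2\lambda_0^{10}$. Since $|u(z)-u(z_0)|\ge|z-z_0|$, all minimisers of $z\mapsto\frac12|w-u(z)|^2$ lie in the ball $|z-z_0|\le4\lambda_0^{10}$. In this ball the Hessian of that function is
\[
du^2+(u-w)\cdot D^2u=du^2+O(\lambda_0^4)\ge\tfrac12du^2\geq\tfrac12g_0 .
\]
So there is a unique minimiser $\pi(w)$. Put $n(w)=w-u(\pi(w))$. By the implicit function theorem $\pi$ and $n$ are smooth, with $|D\pi|\le2$ and $|Dn|\le3$, and their higher derivatives are bounded by powers of $1/\lambda_0$. On the range of $u$, the differential $Dn$ is the orthogonal projection onto the normal space.

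\textbf{Step 3: the force in the core.} On the union of the balls considered in Step 2 we put
\[
\Theta_2(w)=\eta(t/t_2)\,\eta\bigl(2|n|^2\lambda^{-20}\bigr)\,\mathsf N\cdot n ,
\]
where $t$, $\lambda$ and $\mathsf N$ are evaluated at $\pi(w)$. Elsewhere we put $\Theta_2=0$. Where $\Theta_2\neq0$ we have $|n|\le\lambda^{10}$ and $R\le2\lambda^{-\eps}$ at $\pi(w)$. By \eqref{eq-ucrit}, $|w|\ge(1-\eps)\mu/t$ there. Consequently only values of $t$ bounded away from $0$ contribute on bounded sets, and $\Theta_2$ is smooth on $\R^{46}$. For small $t_2$ we have $|\Theta_2|\le\frac14$. Moreover,
\[
|\nabla\Theta_2|\lesssim|\mathsf N|+\lambda^{10}\bigl(|D\mathsf N|+t^{-3}|\mathsf N|\bigr)\lesssim\lambda^{-2-3\eps},
\]
while
\[
e^{4\pi|w|^2}\ge\lambda^{-2(1+\kappa)(1-\eps)^2}\ge\lambda^{-2-3\eps}.
\]
The higher derivatives of $\Theta_2$ are bounded by powers of $1/\lambda$, and hence by $C_ke^{C_k|w|^2}$. For $z\in\cC_T$ with $T$ small, we have $\nabla\Theta_2(u(z))=\mathsf N(z)$.

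Finally, let $\beta:\R^{46}\to[0,1]$ be smooth, vanish only at $0$, and equal $1$ for $|w|\ge1$. Since $a\ge2$ in the cone, $V=\beta\,(1+\Theta_1+\Theta_2)$ has all the required properties.
\end{proof}

\section{The main results}\label{sec-main}

We begin with the positive result with which the examples are to be compared. For the scalar model equation it is contained in \cite{IMM1}. We include a short proof which covers systems.

\begin{theorem}\label{thm-global}
Let $V:\R^m\to[0,\infty)$ be smooth, with $V(0)=0$ and $|\nabla V(w)|\le Ce^{\alpha|w|^2}$ for some $\alpha>0$. If $(u_0,u_1)\in C_c^\infty(\R^2;\R^m)^2$ and $\cH(u_0,u_1)<4\pi/\alpha$, then \eqref{eq-NLW} has a global smooth solution on $\R^2$.
\end{theorem}

\begin{proof}[\textbf{Proof of Theorem \ref{thm-global}}]
Suppose that the life span $T^*$ of the smooth solution is finite. It suffices to bound $u$ on $[0,T^*)\times\R^2$. The solution is supported in a fixed disc $B$. For $t_0<T^*$ and $x_0\in\R^2$ put
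\[
\tilde u_{t_0}(x)=u\bigl((t_0-|x-x_0|)_+,\,x\bigr).
\]
The energy identity on the backward cone with vertex $(t_0,x_0)$ gives $\|\nabla\tilde u_{t_0}\|_{L^2}^2\le\cH$. By \eqref{eq-Moser} there is $p\in(1,\frac43)$ such that $\|\nabla V(\tilde u_{t_0})\|_{L^p}\le C$, uniformly in $t_0$ and $x_0$. Let $u_{\rm lin}$ be the free wave with the same data. We foliate the solid cone by the cones with vertices $(t_0-\tau,x_0)$. The Duhamel formula and the H\"older inequality, with $p'>4$, give
\[
|u-u_{\rm lin}|(t_0,x_0)\le\int_0^{t_0}\!\!\int_{\R^2}\frac{|\nabla V(\tilde u_{t_0-\tau}(x))|}{\sqrt{\tau(\tau+2|x-x_0|)}}\,dx\,d\tau\lesssim\int_0^{T^*}\tau^{2/p'-1}d\tau<\infty .\qedhere
\]
\end{proof}

\subsection{Explosion just above the critical growth}

\begin{theorem}\label{thm-super}
Let $q>1$, $R_0>0$ and $m=226$. There is a smooth potential $V$ on $\R^m$ such that
\begin{itemize}
\item[(i)] $V_0\le V\le2V_0$, and $V(w)=V_0(w)$ for $|w|\le R_0$;
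\item[(ii)] $V/V_0$ is non-decreasing along rays, and in particular $w\cdot\nabla V(w)\ge4V(w)$;
\item[(iii)] $|\nabla^kV(w)|\le C_k\exp\bigl(|w|^2\log^q(e+|w|)\bigr)$ for every $k\ge0$;
\item[(iv)] for every disc $D$ centred at $0$ and every $\eps_0>0$ there are data in $C_c^\infty(D)$ with $\cH(u_0,u_1)<\eps_0$ which explode by a time $T<\eps_0$.
\end{itemize}
Moreover, the energy of the exploding solution in the disc $B_{T-t}$ tends to zero as $t\nearrow T$.
\end{theorem}

\begin{proof}[\textbf{Proof of Theorem \ref{thm-super}}]
Let $u$ and $V$ be as in Proposition \ref{prop-super}. Properties (i)--(iii) are contained in that proposition, since $w\cdot\nabla V_0\ge4V_0$. The function $u(T-t,x)$ solves the equation in the cone of Definition \ref{def-expl}, and $|u|\ge a\to\infty$ at the vertex. By \eqref{eq-tensor}, the energy of $u(t)$ in $B_t$ is $2\pi cs+4\pi E$, which tends to $0$.

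It remains to extend $u(T,\cdot)$ and $-u_t(T,\cdot)$ from $\overline B_T$ to data of small energy. For $u_1$ we take any extension in $C_c^\infty(B_{2T})$ which at most doubles the $L^2$ norm. Let $\bar u$ be the mean of $u(T,\cdot)$ over $B_T$. We apply the Stein extension operator \cite[Chapter VI]{Stein} and the Poincar\'e inequality on the unit disc, and rescale. This extends $u(T,\cdot)-\bar u$ to a function $f\in C_c^\infty(B_{2T})$ with
\[
\|\nabla f\|_{L^2}\lesssim\|\nabla u(T)\|_{L^2(B_T)}.
\]
Choose $\psi\in C_c^\infty(D)$ equal to $1$ on $B_T$, with $\|\nabla\psi\|_{L^2}^2\lesssim1/\log(1/T)$, and put $u_0=f+\psi\bar u$. Since $|\bar u|^2=o(\log(1/T))$, the norms $\|\nabla u_0\|_{L^2}$ and $\|u_1\|_{L^2}$ tend to $0$ with $T$. Finally, $V_0(\theta w)\le\theta^4V_0(w)$ for $0\le\theta\le1$. So (i) and \eqref{eq-Moser} give $\int V(u_0)\,dx\lesssim\|\nabla u_0\|_{L^2}^4\to0$.
\end{proof}

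\begin{remark}
The solution in Theorem \ref{thm-super} satisfies $|u|^2\simeq s/(\log s)^{q_0}$ throughout the cone, where $s=\log(1/(T-t))$ and $q_0>1$. The value $q_0=1$ cannot be reached by a solution whose circular means are this large. Indeed, let $\bar u(s)$ be the mean of $u$ over the circle $r=T-t$. Finiteness of the energy flux gives $\int^\infty|\bar u'|^2ds<\infty$, and then $\int^\infty|\bar u|^2s^{-2}ds<\infty$ by the Hardy inequality. We do not know whether a different mechanism allows $0<q\le1$ in Theorem \ref{thm-super}.
\end{remark}

\subsection{Explosion at the critical growth}

\begin{theorem}\label{thm-crit}
Let $\eps_0>0$ and $m=46$. There is a smooth potential $V\ge0$ on $\R^m$, vanishing only at $0$, such that
\[
|\nabla V(w)|\le Ce^{4\pi|w|^2},\qquad |\nabla^kV(w)|\le C_ke^{C_k|w|^2},\quad k\ge2,
\]
with the following property. For every disc $D$ centred at $0$ there are data in $C_c^\infty(D)$ with $\cH(u_0,u_1)<1+\eps_0$ which explode by a time $T<\eps_0$.
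\end{theorem}

\begin{proof}[\textbf{Proof of Theorem \ref{thm-crit}}]
Let $u$ and $V$ be as in Proposition \ref{prop-crit}, with $15\kappa<\eps_0$. We have $|u(t,0)|\ge a(t,0)\to\infty$ as $t\to0$. Let $\psi\in C_c^\infty(D\cap B_{1/2})$ satisfy $0\le\psi\le1$ and $\psi=1$ near $0$. For small $T$ we take
\[
u_0=\psi\,u(T,\cdot),\qquad u_1=-\psi\,u_t(T,\cdot).
\]
These data explode by time $T$. To estimate their energy we use $du^2=da^2+H+2g_0$. By \eqref{eq-a}, as $T\to0$,
\[
\int\psi^2|\nabla a|^2dx=2\pi T^2\log(1/\lambda)+o(1)\to1+\kappa,\qquad \int\psi^2a_t^2\,dx\to\int\psi^2\log^2r\,dx .
\]
The contribution of $H$ tends to $4\pi\kappa$ by \eqref{eq-core}. For small $T$, the function $u(T,\cdot)$ and its gradient are bounded on the support of $\nabla\psi$ by a constant independent of $\psi$. The potential $V$ is bounded. Therefore
\[
\limsup_{T\to0}\cH(u_0,u_1)\le1+(1+4\pi)\kappa+C\|\nabla\psi\|_{L^2}^2+C\int_{\operatorname{supp}\psi}(1+\log^2r)\,dx .
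\]
A point has zero capacity in the plane, so we can choose $\psi$ such that the last two terms add up to less than $\kappa$.
\end{proof}

\begin{remark}
By Theorem \ref{thm-global} with $\alpha=4\pi$, the level $1$ in Theorem \ref{thm-crit} is optimal. The potential in Theorem \ref{thm-crit} is positive but, unlike the one in Theorem \ref{thm-super}, it is not monotone along rays. It is bounded, and it is the force $\nabla V$ that has critical size. So there is no conflict with the large data theorem of \cite{Struwe}. The example shows that such a theorem cannot follow from the positivity of the energy and the growth of the nonlinearity alone.
\end{remark}

\subsection{The stochastic equation}
Let $\cO$ be $\R^2$ or a smooth bounded domain, with the Dirichlet or the Neumann condition. Let $W$ be a cylindrical Wiener process on a separable Hilbert space $K$. As in \cite{BR}, consider
\begin{equation}\label{eq-SNLW}
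u_{tt}-\Delta u+\nabla V(u)=G(u)\dot W,\qquad u(0)=u_0,\quad u_t(0)=u_1 .
\end{equation}
By a \emph{bounded local solution} we mean an adapted process $u$ on a stochastic interval $[0,\tau)$ with the following properties. Its paths belong to $C([0,\tau);H^1)\cap C^1([0,\tau);L^2)$, they are bounded on $[0,t]\times\cO$ for each $t<\tau$, and \eqref{eq-SNLW} holds after testing against functions in $C_c^\infty(\cO)$.

\begin{corollary}
Let $D\subset\cO$ be an open disc, which we may assume to be centred at $0$. Suppose that $G(u)k=0$ on $D$ for all $u$ and all $k\in K$. Let $V$, $(u_0,u_1)$ and $T$ be as in Theorem \ref{thm-super} or Theorem \ref{thm-crit}. Then every bounded local solution of \eqref{eq-SNLW} satisfies $\tau\le T$ almost surely.
\end{corollary}

\begin{proof}[\textbf{Proof}]
The stochastic integral vanishes when tested against a function in $C_c^\infty(D)$. Using a countable dense family of such functions, we see that almost every path solves \eqref{eq-NLW} in $[0,\tau)\times D$. On the event $\{\tau>T\}$ the path would be a bounded solution on $[0,T]\times D$. This is impossible by the observation following Definition \ref{def-expl}.
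\end{proof}

\end{document}
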